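# Free subgroups of weakly modular groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-amenable subgroup of a group acting properly on a weakly modular graph of bounded degree contains an undistorted non-abelian free group. No contracting element is assumed. The free subgroups come from random walks, and the proof gives a polynomial bound on the length of their generators.

## 1 Introduction

Let $G$ be a group acting by isometries on a metric space $(X,d)$, and fix a base point $o\in X$. A *Schottky subgroup* of $G$ is a free subgroup $F$ of finite rank at least two whose orbit map $F\to X$ is a quasi-isometric embedding. Such subgroups are the basic geometric source of exponential growth and of non-amenability.

**Contracting elements.** A group that acts properly, is not virtually cyclic and has a strongly contracting element contains Schottky subgroups. In this setting Coulon [Cou24] used shadows and conformal densities on the horocompactification to relate the growth of subgroups to amenability. These methods require a contracting element in the group under study. A subgroup of a group with a contracting element may have none, and a product of two trees or a Euclidean building of higher rank admits none at all.

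For such groups a more basic question comes first: *does non-amenability force a free subgroup?* In general it does not, even for finitely presented groups [Ols80, OS02]. We show that it does in one of the widest classes of combinatorial non-positive curvature.

**Weakly modular graphs.** A connected graph is *weakly modular* if the following conditions hold for every vertex $z$, where $f=d(z,\cdot)$.

- (Triangle) Two adjacent vertices $v,w$ with $f(v)=f(w)=k$ have a common neighbor at which $f=k-1$.
- (Quadrangle) Two non-adjacent vertices $v,w$ with $f(v)=f(w)=k-1$, which have a common neighbor at which $f=k$, also have one at which $f=k-2$.

The class contains the 1-skeleta of CAT(0) cube complexes and of systolic and bucolic complexes, as well as all Helly, modular and dual polar graphs [CCHO20]. Groups acting geometrically on such graphs include hyperbolic groups, Garside groups and Artin groups of type FC [CCGHO25, HO21].

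We use only one feature of these graphs, which we call *confluence*. If $x$ almost lies on a geodesic from $z$ to $y$, then some geodesic from $x$ to $y$ quickly merges with some geodesic from $z$ to $y$ (Definition 2.1). Weakly modular graphs are confluent. So are meshed graphs, among them the basis graphs of matroids, and graphs with convex balls.

**Main results.**

**Theorem 1.1** (see Corollary 5.3). *Let $G$ be a group acting properly on a confluent graph of bounded degree, for instance a weakly modular one. Every subgroup of $G$ is amenable or contains a Schottky subgroup.*

In particular, a subgroup that is torsion or satisfies a law is amenable, and every infinite subgroup with property (T) contains a non-abelian free group.

*Remark.* The stronger alternative of Tits [Tit72] is known for cube complexes [SW05, CS11] and for two-dimensional complexes, including the systolic ones [OP21, OP22]. Le Bars, Lécureux and Schillewaert treat $\tilde A_2$-buildings using random walks [LLS24]. These proofs rely on hyperplanes or on dimension two. We know of no earlier result for general weakly modular groups. Nor do we know a published proof of Theorem 1.1 for Helly groups, or for systolic groups of arbitrary dimension.

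Theorem 1.1 is a special case of a dichotomy that holds for all actions.

**Theorem 1.2** (see Theorem 5.2). *Let $G$ be any group acting on a confluent graph of bounded degree. Exactly one of the following holds.*

1. *$G$ contains a Schottky subgroup.*
2. *There is a $G$-invariant mean on the orbit $Go$.*

In the second case $G$ preserves a probability measure on the horocompactification of $X$. In the language of [Cou24], this is an invariant conformal density of dimension zero.

The next two results need neither a graph nor local finiteness. They require *finite depth* (Definition 2.5), which is automatic in a confluent graph of bounded degree. Given a probability measure $\mu$ on a countable group $G$, we write $(w_n)$ for the random walk with increments of law $\mu$. If $\mathbb E\,d(o,w_1o)<\infty$, the *drift* is
$$\ell=\lim_{n\to\infty}\frac1n\,\mathbb E\,d(o,w_no).$$

**Theorem 1.3** (see Section 4.2). *Let $G$ be a countable group acting by isometries on a confluent space of finite depth. Let $\mu$ be a symmetric probability measure on $G$ with finite first moment and drift $\ell>0$. Fix $k\geq1$ and $\theta\in(0,1)$. Let $P_n$ be the probability that $k$ independent elements of law $\mu^{*n}$ are a basis of a free group $F$ such that*
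$$(1-\theta)\,\ell n\,|g|\;\leq\; d(o,go)\;\leq\;(1+\theta)\,\ell n\,|g|,\qquad\forall g\in F,$$
*where $|g|$ is the word length in this basis. Then $\limsup_n P_n=1$.*

*Remark.* Random free subgroups were constructed by Guivarc'h and Aoun in linear groups [Gui90, Aou11], by Taylor and Tiozzo for actions on hyperbolic spaces [TT16], and by Choi in the presence of contracting elements [Cho22]. Here no proximality, irreducibility or contraction is assumed.

Without a Schottky subgroup, a symmetric walk must therefore be sublinear. In fact it is slower by a definite power. Set $\sigma(n)=\big(\mathbb E\,d(o,w_no)^2\big)^{1/2}$.

**Theorem 1.4** (see Section 4.3). *For all $\kappa,N\geq1$ there are $C,\alpha>0$ with the following property. Let $G$ be a countable group acting by isometries on a $\kappa$-confluent space of depth at most $N$. Let $\mu$ be a symmetric probability measure on $G$ with $\sigma(1)<\infty$. If*
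$$\sigma(n)>C\,n^{1-\alpha}\,\sigma(1),$$
*then some two elements, each a product of at most $n$ elements of the support of $\mu$, freely generate a Schottky subgroup.*

This yields an effective form of Theorem 1.1, together with a gap for entropy and return probabilities (Corollary 5.4).

*Remark.* We do not prove the full Tits alternative: we leave open whether an amenable subgroup of a group acting *geometrically* on a weakly modular graph is virtually abelian. For proper actions this is false, since the lamplighter group acts properly on a product of two trees. Our method also does not apply to general CAT(0) spaces, as the Euclidean plane is not confluent.

**Strategy.** A random walk with positive drift is almost geodesic. The difficulty is that a path made of almost geodesic pieces may turn slowly and close up. Contraction prevents this, and we need a substitute.

We call a triple $(x,y,y')$ *stable* if every observer who sees the step from $x$ to $y$ as going straight away also sees the step from $y$ to $y'$ that way, *with the same error*. Stability propagates along a path of any length without loss. It plays the role that the avalanche principle [GS01] plays for products of matrices.

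The main point is that an almost geodesic path can be unstable at only boundedly many scales (Proposition 3.3). We use confluence to remove the errors one at a time. Each instability then becomes a strict inclusion between two shadows of a single point, and the depth bounds the number of such inclusions. By the pigeonhole principle, there is a scale at which the walk is stable with high probability.

## 2 Confluent spaces

**Notations and vocabulary.** Graphs are connected, and we identify a graph with its vertex set endowed with the path metric. For points $x,y,z$ of a metric space $X$, the *Gromov product* and the *interval* are
$$\langle y,z\rangle_x=\tfrac12\big[d(y,x)+d(x,z)-d(y,z)\big],\qquad I(y,z)=\{x\in X:\langle y,z\rangle_x=0\}.$$
The Gromov product is 1-Lipschitz in each of its three variables. A sequence $x_0,\dots,x_m$ is *$\varepsilon$-aligned* if $\langle x_i,x_l\rangle_{x_j}\leq\varepsilon$ whenever $i\leq j\leq l$.

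**Definition 2.1.** Let $\kappa\geq1$. A metric space $X$ is *$\kappa$-confluent* if for all $x,y,z\in X$ there is a point
$$p\in I(x,y)\cap I(z,y)\quad\text{with}\quad d(x,p)\leq\kappa\,\langle z,y\rangle_x .$$
It is *confluent* if it is $\kappa$-confluent for some $\kappa$.

Trees are 1-confluent. Webster and Winchester [WW06] used a related, qualitative merging condition to decide when all horofunctions of a graph are Busemann points.

### 2.1 Examples

A graph is *meshed* if for all vertices $z,v,w$ with $d(v,w)=2$, some common neighbor $u$ of $v$ and $w$ satisfies $2d(z,u)\leq d(z,v)+d(z,w)$. The next two lemmas rest on classical arguments of metric graph theory, see [BC08].

**Lemma 2.2.** *Weakly modular graphs are meshed.*

*Proof.* Let $f=d(z,\cdot)$. Choose a common neighbor $u$ of $v$ and $w$, and set $k=f(u)$. We may assume that $f(v)+f(w)<2k$. If $f(v)=f(w)=k-1$, the quadrangle condition gives the required vertex.

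Otherwise we may assume that $f(v)=k-1$ and $f(w)=k$. We need a common neighbor of $v$ and $w$ at which $f\leq k-1$. The triangle condition gives a common neighbor $t$ of $u$ and $w$ with $f(t)=k-1$. If $t$ is adjacent to $v$, we are done. If not, the quadrangle condition gives a common neighbor $s$ of $v$ and $t$ with $f(s)=k-2$. Then $d(w,s)=d(w,v)=2$. The triangle condition based at $w$ gives a vertex $u'$ adjacent to $s$, $v$ and $w$, and $f(u')\leq f(s)+1=k-1$. ∎

**Lemma 2.3.** *Meshed graphs are 2-confluent.*

*Proof.* Let $x,y,z$ be vertices and $f=d(z,\cdot)$. Among the geodesics $y=v_0,\dots,v_m=x$, choose one minimizing $\sum_i f(v_i)$. Since the graph is meshed, minimality gives
$$2f(v_i)\leq f(v_{i-1})+f(v_{i+1}),\qquad 0<i<m.$$
The increments of $f$ along this geodesic are thus non-decreasing, and they lie in $\{-1,0,1\}$. Let $p$ be the end of the maximal initial segment on which they equal $-1$. Then $p\in I(x,y)\cap I(z,y)$ and $f(x)\geq f(p)$. Hence
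$$2\langle z,y\rangle_x=f(x)-f(p)+d(x,p)\geq d(x,p).\qquad∎$$

**Lemma 2.4.** *Graphs with convex balls are 4-confluent.*

*Proof.* A *metric triangle* is a triple of vertices whose three intervals meet pairwise only in their common endpoint. Any three vertices $x,y,z$ have a *quasi-median* [CCHO20, Chapter 2]. This is a metric triangle $x',y',z'$ such that the sequences $(x,x',y',y)$, $(y,y',z',z)$ and $(z,z',x',x)$ are 0-aligned. Then $y'\in I(x,y)\cap I(z,y)$, and
$$d(x,y')=d(x,x')+d(x',y'),\qquad \langle z,y\rangle_x=d(x,x')+\langle z',y'\rangle_{x'}.$$
It suffices to show that $d(x',y')\leq4\langle z',y'\rangle_{x'}$. We may assume that $x'\neq y'$. Then $x'\notin I(z',y')$, so $\langle z',y'\rangle_{x'}\geq1/2$.

In a graph with convex balls, every metric triangle is equilateral or lies in a pentagon [CCG23]. In the first case $d(x',y')=2\langle z',y'\rangle_{x'}$. In the second case $d(x',y')\leq2$. ∎

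### 2.2 Shadows

The *shadow* of $p$ seen from $y$ is
$$\mathcal O_y(p)=\{z\in X: p\in I(y,z)\}.$$
It is the trace on $X$ of the shadow of radius zero in [Cou24]. Shadows shrink as the light source recedes:
$$y\in I(p,y')\quad\Longrightarrow\quad\mathcal O_{y'}(p)\subset\mathcal O_y(p).\tag{1}$$

**Definition 2.5.** The *depth* of $X$ is the supremum of the integers $N$ for which there are points $p,y_1,\dots,y_N$ with
$$\mathcal O_{y_1}(p)\supsetneq\mathcal O_{y_2}(p)\supsetneq\dots\supsetneq\mathcal O_{y_N}(p).$$

For example, an $\ell^1$-product of $r$ trees has depth at most $r+1$, whatever their valence. The next lemma adapts the argument of Cannon and Neumann–Shapiro for the finiteness of cone types [Can84, NS95].

**Lemma 2.6.** *A $\kappa$-confluent graph of degree at most $\Delta$ has finite depth, bounded in terms of $\kappa$ and $\Delta$.*

*Proof.* Fix a vertex $p$, and let $B$ be the closed ball of radius $\kappa$ about $p$. We claim that $\mathcal O_y(p)$ is determined by the restriction to $B$ of $d(y,\cdot)-d(y,p)$. The number of such restrictions is bounded in terms of $\kappa$ and $\Delta$, so the lemma follows.

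Suppose that $y$ and $y'$ give the same restriction, and that $\mathcal O_y(p)\setminus\mathcal O_{y'}(p)$ is not empty. Choose $z$ in this set as close to $p$ as possible. Then $z\neq p$. A neighbor of $z$ in $I(p,z)$ belongs to $\mathcal O_y(p)$, hence to $\mathcal O_{y'}(p)$ by minimality. It follows that $0<\langle y',z\rangle_p\leq1$.

By confluence there is $q\in I(y',z)\cap B$. Therefore
$$\begin{aligned}d(y,z)&\leq d(y,q)+d(q,z)\\&=d(y,p)-d(y',p)+d(y',q)+d(q,z)\\&=d(y,p)-d(y',p)+d(y',z)\\&<d(y,p)+d(p,z).\end{aligned}$$
This contradicts $z\in\mathcal O_y(p)$. ∎

## 3 Stable triples

**Definition 3.1.** Let $\tau\geq0$. A triple $(x,y,y')$ is *$\tau$-stable* if for every $z\in X$,
$$\langle z,y\rangle_x\leq\tau\quad\Longrightarrow\quad\langle z,y'\rangle_y\leq\tau .$$

**Lemma 3.2** (Local to global). *Let $x_0,\dots,x_m$ be a sequence in which every three consecutive points form a $\tau$-stable triple. Then*
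$$d(x_0,x_m)\geq\sum_{i=0}^{m-1}\big[d(x_i,x_{i+1})-2\tau\big].$$

*Proof.* We have $\langle x_0,x_1\rangle_{x_0}=0$. Applying stability with $z=x_0$, we get by induction $\langle x_0,x_{i+1}\rangle_{x_i}\leq\tau$ for every $i<m$. This means that
$$d(x_0,x_{i+1})\geq d(x_0,x_i)+d(x_i,x_{i+1})-2\tau.$$
Summing over $i$ gives the result. ∎

From now until the end of Section 4, the space $X$ is $\kappa$-confluent of depth at most $N$. We set $\Lambda=10\kappa^2$.

**Proposition 3.3.** *Let $x,y_1,\dots,y_{K+1}$ be an $\varepsilon$-aligned sequence. Let $\tau_1,\dots,\tau_K$ satisfy $\tau_j\geq\Lambda\tau_{j+1}$ for $j<K$, and $\tau_K\geq\Lambda\varepsilon$. Then there are at most $N-1$ indices $j$ for which $(x,y_j,y_{j+1})$ is not $\tau_j$-stable.*

*Proof.* Assume that there are $N$ such indices $j_1<\dots<j_N$. For $i\leq N$, set $u_i=y_{j_i}$ and $t_i=\tau_{j_i}$. Set also $u_{N+1}=y_{j_N+1}$ and $t_{N+1}=\varepsilon$. Then $t_i\geq\Lambda t_{i+1}$ for every $i\leq N$.

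Let $z_i$ witness the failure of stability at the index $j_i$. The triangle inequality gives, for any four points,
$$\langle z,u'\rangle_u\geq\langle z,v\rangle_u-\langle u,u'\rangle_v .$$
We apply this with $z=z_i$, $u=u_i$, $v=y_{j_i+1}$ and $u'=u_{i+1}$. Since the sequence is $\varepsilon$-aligned, we obtain
$$\langle z_i,u_i\rangle_x\leq t_i\qquad\text{and}\qquad\langle z_i,u_{i+1}\rangle_{u_i}>t_i-\varepsilon .\tag{2}$$

*Removing the errors.* We build points $p_i$ and $v_i$ by downward induction, starting from $p_{N+1}=x$ and $v_{N+1}=u_{N+1}$. Suppose that $p_{i+1}$ and $v_{i+1}$ are defined. By confluence, we can choose first $v_i$ and then $p_i$ so that
$$\begin{aligned}v_i&\in I(p_{i+1},v_{i+1}),&d(u_i,v_i)&\leq\kappa\,\langle p_{i+1},v_{i+1}\rangle_{u_i},\\ p_i&\in I(p_{i+1},v_i)\cap I(z_i,v_i),&d(p_{i+1},p_i)&\leq\kappa\,\langle z_i,v_i\rangle_{p_{i+1}}.\end{aligned}$$

Let $a_i=d(x,p_i)$ and $b_i=d(u_i,v_i)$. We claim that $a_i+b_i\leq2\kappa t_i$ for every $i$. This is clear for $i=N+1$. Assume that it holds for $i+1$. Using $\langle x,u_{i+1}\rangle_{u_i}\leq\varepsilon\leq t_{i+1}$ and the first inequality in (2), we get
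$$\begin{aligned}b_i&\leq\kappa(\varepsilon+a_{i+1}+b_{i+1})\leq3\kappa^2t_{i+1},\\ a_i&\leq a_{i+1}+\kappa(t_i+a_{i+1}+b_i)\leq\kappa t_i+7\kappa^3t_{i+1}.\end{aligned}$$
Hence $a_i+b_i\leq\kappa t_i+10\kappa^3t_{i+1}\leq2\kappa t_i$, which proves the claim.

The second inequality in (2) survives the perturbation:
$$\langle z_i,v_{i+1}\rangle_{v_i}>t_i-\varepsilon-b_i-b_{i+1}\geq t_i-6\kappa^2t_{i+1}\geq0.$$
In other words,
$$v_i\notin I(z_i,v_{i+1}),\qquad 1\leq i\leq N.\tag{3}$$

*A chain of shadows.* Let $p=p_1$. By construction, each sequence $p_{i+1},p_i,v_i,v_{i+1}$ is 0-aligned. It follows by upward induction on $i$ that
$$p\in I(p_i,v_i)\qquad\text{and}\qquad v_i\in I(p,v_{i+1}),\qquad 1\leq i\leq N.$$
By (1), the second relation gives $\mathcal O_{v_{i+1}}(p)\subset\mathcal O_{v_i}(p)$. We show that this inclusion is strict.

Since $p_i\in I(z_i,v_i)$ and $p\in I(p_i,v_i)$, we have $p\in I(z_i,v_i)$. That is, $z_i\in\mathcal O_{v_i}(p)$. If $z_i$ also belonged to $\mathcal O_{v_{i+1}}(p)$, then $z_i,p,v_i,v_{i+1}$ would be 0-aligned, contradicting (3).

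Thus $\mathcal O_{v_1}(p)\supsetneq\dots\supsetneq\mathcal O_{v_{N+1}}(p)$. This is impossible, as $X$ has depth at most $N$. ∎

## 4 Random walks

In this section $G$ is a countable group acting by isometries on $X$.

### 4.1 A criterion in finite time

**Proposition 4.1.** *Let $k\geq1$ and $\theta,\eta\in(0,1)$. There are an integer $m\geq4$ and $\delta\in(0,1)$, depending only on $\kappa,N,k,\theta,\eta$, with the following property. Let $\mu$ be a symmetric probability measure on $G$, and let $r>0$. Assume that with probability at least $1-\delta$,*
$$\big|\,d(w_io,w_jo)-r|i-j|\,\big|\leq\delta r,\qquad 0\leq i,j\leq m.\tag{4}$$
*Then there is an integer $n\in[1,m]$ such that, with probability at least $1-\eta$, $k$ independent elements of law $\mu^{*n}$ are a basis of a free group $F$ satisfying*
$$(1-\theta)\,rn\,|g|\leq d(o,go)\leq(1+\theta)\,rn\,|g|,\qquad\forall g\in F.$$

*Proof.* Fix an integer $K\geq32k^2N/\eta$, and set
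$$m=2^{K+1},\qquad\delta=\min\Big\{\frac1K,\ \frac\eta{4k},\ \frac{\theta}{2\Lambda^{K+1}}\Big\},\qquad\tau_j=\frac{\theta r}{\Lambda^{j}}.$$

*Choosing the scale.* Let $y_j=w_{2^j}o$. For $1\leq j\leq K$, let $E_j$ be the event that $(o,y_j,y_{j+1})$ is not $\tau_j$-stable. When (4) holds, the sequence $o,y_1,\dots,y_{K+1}$ is $2\delta r$-aligned. Since $\tau_K\geq\Lambda\cdot2\delta r$, Proposition 3.3 shows that at most $N-1$ of the events $E_j$ then occur. Hence
$$\sum_{j=1}^K\mathbb P(E_j)\leq N-1+K\delta\leq N.$$
Choose $j$ with $\mathbb P(E_j)\leq N/K$, and set $s=2^j$ and $\tau=\tau_j$. If $u$ and $v$ are independent of law $\mu^{*s}$, then $(o,uo,uvo)$ has the same law as $(o,y_j,y_{j+1})$. So this triple is $\tau$-stable with probability at least $1-N/K$.

*Building the free group.* Let $g_1,\dots,g_{2k}$ be independent of law $\mu^{*s}$. The elements $a_i=g_{2i-1}g_{2i}$ are independent of law $\mu^{*n}$, where $n=2s\leq m$. Consider the following two conditions.

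1. The triple $(o,uo,uvo)$ is $\tau$-stable whenever $u=g_i^{\pm1}$ and $v=g_{i'}^{\pm1}$ with $i\neq i'$.
2. We have $|d(o,g_io)-rs|\leq\delta r$ for every $i$.

The first condition concerns at most $16k^2$ pairs $(u,v)$. As $\mu$ is symmetric, each pair consists of two independent elements of law $\mu^{*s}$. So both conditions hold with probability at least
$$1-16k^2N/K-2k\delta\geq1-\eta.$$

Assume that they hold. Let $g$ be represented by a reduced word of length $q\geq1$ in the letters $a_i^{\pm1}$. Expand it into a word $h_1\cdots h_{2q}$ in the letters $g_i^{\pm1}$. Two consecutive letters of this word have distinct indices. (This is why each $a_i$ is made of two blocks: it takes care of the subwords $a_ia_i$.)

Lemma 3.2 therefore applies to the points $x_l=h_1\cdots h_lo$, and gives
$$2q(rs-\delta r-2\tau)\leq d(o,go)\leq2q(rs+\delta r).$$
Since $\delta r+2\tau\leq\theta r$, these are the announced bounds. In particular $g\neq1$, so $a_1,\dots,a_k$ is a free basis. ∎

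### 4.2 Positive drift

*Proof of Theorem 1.3.* Let $\eta\in(0,1)$, and let $m,\delta$ be given by Proposition 4.1. By the subadditive ergodic theorem, $d(o,w_no)/n$ converges to $\ell$ in probability. Moreover $d(w_{it}o,w_{jt}o)$ has the same law as $d(o,w_{|i-j|t}o)$.

For every sufficiently large $t$, the measure $\mu^{*t}$ therefore satisfies the hypothesis of Proposition 4.1 with $r=\ell t$. Hence $P_n\geq1-\eta$ for some $n\in[t,mt]$. As $\eta$ is arbitrary, the theorem follows. ∎

*Remark.* Finite depth cannot be dropped. The solvable group $\mathbb Z/2\wr\mathbb Z^3$ acts on the infinite-dimensional hypercube $\bigoplus_{\mathbb Z^3}\mathbb Z/2$, which is 1-confluent. The distance to the origin counts the lit lamps. For a simple random walk this number grows linearly, because $\mathbb Z^3$ is transient.

### 4.3 A gap for the rate of escape

*Proof of Theorem 1.4.* Let $m,\delta$ be given by Proposition 4.1 for $k=2$ and $\theta=\eta=1/2$. Set $\gamma=(\delta^2/5m)^2$.

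**Claim.** *If $\sigma(m)\geq(1-\gamma)\,m\,\sigma(1)>0$, then $\mu$ satisfies the hypothesis of Proposition 4.1 with $r=\sigma(1)$.*

Rescale the metric so that $\sigma(1)=1$. This affects neither confluence nor depth. Let
$$A_i=d(w_{i-1}o,w_io),\qquad S=A_1+\dots+A_m,\qquad R=d(o,w_mo)\leq S.$$
The $A_i$ are independent and identically distributed, with $\mathbb EA_i^2=1$. Therefore
$$(1-2\gamma)m^2\leq\mathbb ER^2\leq\mathbb ES^2=m^2-m(m-1)\operatorname{Var}(A_1).$$
It follows that $\operatorname{Var}(A_1)\leq4\gamma$. Since $0\leq\mathbb EA_1\leq1$, we obtain
$$\mathbb E(A_1-1)^2=2(1-\mathbb EA_1)\leq2\operatorname{Var}(A_1)\leq8\gamma,\qquad\mathbb E(S-R)^2\leq\mathbb E(S^2-R^2)\leq2\gamma m^2.$$

For $i\leq j$, the triangle inequality gives
$$0\leq A_{i+1}+\dots+A_j-d(w_io,w_jo)\leq S-R.$$
So the left-hand side of (4) is bounded, for all $i,j$ at once, by
$$Z=(S-R)+\sum_{i=1}^m|A_i-1|.$$
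We have $\mathbb EZ\leq3m\sqrt{2\gamma}\leq5m\sqrt\gamma=\delta^2$. Markov's inequality gives $\mathbb P(Z>\delta)\leq\delta$, which proves the claim.

Now assume that no two products of at most $n$ elements of the support of $\mu$ freely generate a Schottky subgroup. The function $\sigma$ is subadditive, by Minkowski's inequality. Applying the claim and Proposition 4.1 to $\mu^{*m^i}$, we get
$$\sigma(m^{i+1})\leq(1-\gamma)\,m\,\sigma(m^i)\qquad\text{whenever }m^{i+1}\leq n.$$
(If $\sigma(m^i)=0$, this follows from subadditivity alone.)

Define $\alpha>0$ by $m^{-\alpha}=1-\gamma$, and note that $m^{1-\alpha}\geq2$. Then $\sigma(m^i)\leq m^{i(1-\alpha)}\sigma(1)$ whenever $m^i\leq n$. Writing $n$ in base $m$, we conclude that
$$\sigma(n)\leq m\sum_{m^i\leq n}m^{i(1-\alpha)}\sigma(1)\leq2m\,n^{1-\alpha}\sigma(1).$$
The theorem holds with $C=2m$. ∎

## 5 Applications

From now on, $X$ is a $\kappa$-confluent graph of degree at most $\Delta$. By Lemma 2.6, the results of Section 4 apply to it.

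### 5.1 Amenability

Let $\nu_n$ be the law of $w_no$, and write $H$ for Shannon entropy. The sphere of radius $r$ has at most $\Delta^r$ vertices. So the weights $\frac12(2\Delta)^{-d(o,x)}$ have total mass at most one, and Gibbs' inequality gives
$$H(\nu_n)\leq\log(2\Delta)\,\mathbb E\,d(o,w_no)+\log2.\tag{5}$$

The next lemma is the classical entropy argument of Guivarc'h and Kaimanovich–Vershik [Gui80, KV83], written for an action that need not be proper.

**Lemma 5.1.** *Let $G$ be a countable group acting on $X$. Let $\mu$ be a probability measure with finite first moment whose support generates $G$. If $\mu$ has zero drift, then $Go$ carries a $G$-invariant mean.*

*Proof.* By (5), $H(\nu_n)$ is finite and $H(\nu_n)/n\to0$. We have $\nu_{i+1}=\sum_g\mu(g)\,g_*\nu_i$ and $H(g_*\nu_i)=H(\nu_i)$. Writing $D$ for relative entropy, Pinsker's inequality yields
$$H(\nu_{i+1})-H(\nu_i)=\sum_g\mu(g)\,D(g_*\nu_i\,\|\,\nu_{i+1})\geq\frac12\sum_g\mu(g)\,\|g_*\nu_i-\nu_{i+1}\|_1^2.$$
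Let $\bar\nu_n=(\nu_0+\dots+\nu_{n-1})/n$, and let $g$ be in the support of $\mu$. Summing over $i$ and applying the Cauchy–Schwarz inequality, we get
$$\|g_*\bar\nu_n-\bar\nu_n\|_1\leq\sqrt{\frac{2H(\nu_n)}{n\,\mu(g)}}+\frac2n .$$
The right-hand side tends to zero. Any weak-* accumulation point of $(\bar\nu_n)$ in $\ell^\infty(Go)^*$ is thus an invariant mean. ∎

**Theorem 5.2.** *A group $G$ acting on $X$ contains a Schottky subgroup if and only if $Go$ carries no $G$-invariant mean.*

*Proof.* A non-trivial element of a Schottky subgroup $F$ has unbounded orbits, so $F$ acts freely on $X$. As $F$ is not amenable, it preserves no mean on $Go$.

Conversely, assume that $G$ has no Schottky subgroup. Let $G_0\subset G$ be a finitely generated subgroup. Let $\mu$ be the uniform measure on a finite symmetric generating set of $G_0$. By Theorem 1.3, $\mu$ has zero drift. By Lemma 5.1, the set of $G_0$-invariant means on $Go$ is not empty.

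As $G_0$ varies, these sets are weak-* compact and have the finite intersection property. Any mean in their intersection is $G$-invariant. ∎

**Corollary 5.3.**

1. *If $G$ acts properly on $X$, then every subgroup of $G$ is amenable or contains a Schottky subgroup.*
2. *Every closed subgroup of $\operatorname{Aut}(X)$ is amenable, as a locally compact group, or contains a discrete non-abelian free subgroup.*

*Proof.* Let $L$ be the subgroup in question, and assume that it has no Schottky subgroup. The stabilizer $L_o$ of $o$ is finite in the first case, and compact and open in the second. By Theorem 5.2 there is an invariant mean on $L/L_o$. Composing it with averaging over $L_o$ gives an invariant mean on the bounded continuous functions on $L$. So $L$ is amenable.

Finally, a Schottky subgroup meets the stabilizer of $o$ trivially, so it is discrete. ∎

### 5.2 Effective bounds

**Corollary 5.4.** *There are $C',\alpha>0$, depending only on $\kappa$ and $\Delta$, with the following property. Let $G$ be a group acting properly on $X$ and generated by a finite symmetric set $S$. Let $\mu$ be the uniform measure on $S$, let $\rho$ be its spectral radius, and let $L=\max_{s\in S}d(o,so)$.*

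1. *If $G$ is not amenable, then two elements of word length at most*
$$1+\big(C'L/|\log\rho|\big)^{1/\alpha}$$
*freely generate a Schottky subgroup.*
2. *If $G$ is amenable, then there is $c>0$ such that for every $n\geq1$,*
$$H(\mu^{*n})\leq c\,n^{1-\alpha}\qquad\text{and}\qquad\mu^{*2n}(1)\geq\exp\big(-c\,n^{1-\alpha}\big).$$

*Proof.* Let $C,\alpha$ be the constants of Theorem 1.4. The stabilizer $G_o$ is finite. By Jensen's inequality and (5),
$$-\log\mu^{*2n}(1)\leq H(\mu^{*n})\leq\log(2\Delta)\,\mathbb E\,d(o,w_no)+\log(2|G_o|).\tag{6}$$

Suppose that $G$ is not amenable. Then $\rho<1$ by Kesten's theorem, and $\mu^{*2n}(1)\leq\rho^{2n}$. Dividing (6) by $n$ and passing to the limit, we get
$$\ell\geq\frac{2|\log\rho|}{\log(2\Delta)}.$$
By subadditivity $\sigma(n)\geq\mathbb E\,d(o,w_no)\geq\ell n$, while $\sigma(1)\leq L$. Theorem 1.4 thus applies as soon as $n^\alpha>CL/\ell$. This proves the first statement with $C'=\frac12C\log(2\Delta)$.

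Suppose that $G$ is amenable. Then it has no Schottky subgroup, and Theorem 1.4 gives $\mathbb E\,d(o,w_no)\leq CLn^{1-\alpha}$ for every $n$. The second statement follows from (6). ∎

*Remark.* By the entropy criterion [KV83], the simple random walks on an amenable group acting properly on $X$ all have trivial Poisson boundary. For finitely generated subgroups of weakly modular groups, the following are therefore equivalent: amenability, the Liouville property for some simple random walk, the Liouville property for every simple random walk, and the absence of non-abelian free subgroups.
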